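\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\op{\oplus} \def\ot{\otimes}
\def\k{\Bbbk}
\def\m{\mathfrak{m}}
\def\fa{\mathfrak{a}} \def\fb{\mathfrak{b}} \def\fp{\mathfrak{p}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Tor{\operatorname{Tor}}
\def\GK{\operatorname{GKdim}}
\def\pd{\operatorname{pdim}}
\def\ann{\operatorname{ann}}

\begin{document}
\title{\bf Artin-Schelter regular domains of dimension four are noetherian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an Artin-Schelter regular algebra of global dimension 4 which is generated in degree 1 or has Gelfand-Kirillov dimension 4. We prove that if $A$ is a domain, then $A$ is noetherian, Auslander regular and Cohen-Macaulay. The proof works over every field and uses no classification. It rests on an inequality for the Betti numbers of infinitely generated modules, which also gives a finiteness theorem for syzygies over regular domains of higher dimension. It follows that all PBW deformations of $A$, and of generalized smash products of $A$ with finite dimensional algebras, are noetherian.
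\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a four dimensional Sklyanin algebra. Smith and Stafford showed in \cite{SS} that $A$ is a noetherian domain, by factoring out two central elements and identifying the quotient with a twisted coordinate ring of an elliptic curve. The same behaviour is expected of every regular algebra in the sense of Artin and Schelter \cite{AS}: conjecturally, such an algebra is always a noetherian domain. In dimension 3 this was proved by Artin, Tate and Van den Bergh \cite{ATV1,ATV2}, and by Stephenson \cite{St} for generators of arbitrary degrees. In dimension 4 the noetherian property has been established one family at a time, usually by finding normal elements or Ore extensions; see \cite{LPWZ,ZZ,RZ} and, most recently, \cite{Cl}. The closest general result is \cite[Theorem 3.9]{ATV2}, by which a noetherian regular algebra of global and Gelfand-Kirillov dimension 4 is a domain. In this paper we prove the converse.

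The question is also basic for Poincar\'e-Birkhoff-Witt (PBW) theory. The PBW theorems of \cite{BG,HVZ,Po} decide when a filtered algebra $U$ has a prescribed associated graded algebra, for instance a generalized smash product $A\#S$ with $S$ finite dimensional and not necessarily semisimple. Such a theorem reduces the finiteness properties of $U$ to those of $A$, and one then needs to know that $A$ is noetherian.

The main difficulty is that a regular algebra is not known beforehand to be coherent. Indeed, coherence can fail once the growth condition is dropped from the definition \cite{G}. A finitely presented module might thus have infinitely many syzygies and no Hilbert polynomial, and the usual arguments with multiplicities cannot begin. Our first result deals with this point (cf. Theorem \ref{thmA}).

\medskip
\noindent{\bf Theorem A.} {\it Let $A$ be an Artin-Schelter regular domain of dimension $d\ge3$ with $\GK A\ge 3$. Let $M$ be a finitely generated graded module with minimal free resolution $P_\bullet$. If $P_0,\dots,P_{d-3}$ are finitely generated, then so are all the $P_i$. In particular, $A$ is graded coherent if $d=4$.}
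\medskip

The proof starts from the fact that, over a domain, a general morphism from a free module to an injective module has maximal rank in every degree. Its cokernel therefore has a known Hilbert function. Mapping a syzygy module into such cokernels gives a linear inequality for each initial segment of its Betti numbers. Polynomial growth and the integrality of the Betti numbers then leave no room for generators of large degree.

In Section \ref{sec3} we pass from coherence to the ascending chain condition, and obtain the main result (cf. Theorem \ref{thmB}).

\medskip
\noindent{\bf Theorem B.} {\it Let $A$ be an Artin-Schelter regular algebra of dimension 4 which is generated in degree 1 or satisfies $\GK A=4$. If $A$ is a domain, then $A$ is left and right noetherian, Auslander regular and Cohen-Macaulay.}
\medskip

Thus, for algebras of global and Gelfand-Kirillov dimension 4, the two halves of the conjecture are equivalent. We do not prove that every such algebra is a domain, and this is the part of the conjecture that remains. The consequences for PBW deformations are given in Section \ref{sec4}.

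Several ingredients have classical sources. The maximal rank lemma is the standard argument that a transitive space of matrices contains a matrix of full rank (cf. \cite{DMR}), and the modules it produces are analogues of the compressed algebras of Iarrobino \cite{I}. The inequality for Betti numbers is in the spirit of those of Eisenbud and Schreyer \cite{ES} for polynomial rings. The combination of Hilbert series with the double Ext spectral sequence follows the treatment of dimension 3 in \cite{ATV2}.

Throughout, $\k$ is an arbitrary field and $\dim$ means $\dim_\k$. Modules are graded right modules unless otherwise stated, and submodules and right ideals are graded. Every statement has a left version, which we use freely.

\section{Artin-Schelter regular algebras}\label{sec1}

Let $A=\k\op A_1\op A_2\op\cdots$ be a locally finite graded algebra and $\m=A_{\ge1}$. The shift of a module is given by $M(j)_n=M_{n+j}$. We write $DM$ for the graded vector space dual and $H_M(t)$ for the Hilbert series. The symbols $\Hom_A$ and $\Ext_A$ refer to morphisms of degree zero, and $\underline{\Ext}^i_A(M,N)=\bigoplus_j\Ext^i_A(M,N(j))$. We abbreviate
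$$E^iM=\underline{\Ext}^i_A(M,A).$$
The algebra $A$ is {\it Artin-Schelter regular of dimension $d$} if it has global dimension $d$ and finite Gelfand-Kirillov dimension, $E^i\k=0$ for $i\ne d$, and $E^d\k\cong\k(l)$ for some $l$. From now on $A$ is such an algebra, with $d\ge3$.

\subsection{Hilbert series}

We recall the following from \cite[Corollary 2.2 and Proposition 3.1]{StZ}. The terms of the minimal free resolution of $\k_A$ are finitely generated, and its dual is the minimal free resolution of ${}_A\k(l)$. In particular, $A$ is generated by finitely many elements of degree at most $l$. Moreover, with $g=\GK A$,
$$H_A(t)=1/p(t),\qquad p(t)=(1-t)^gq(t)=(-1)^dt^lp(t^{-1}),$$
where $q\in\mathbb Z[t]$, $q(1)>0$, and all roots of $q$ are roots of unity.

If $A$ is a domain, then it is an Ore domain on both sides, because its Gelfand-Kirillov dimension is finite \cite{KL}. We then write $Q$ for its graded quotient ring. It is flat over $A$ on both sides, and all graded $Q$-modules are free.

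The next lemma is essentially in \cite[Section 1]{LPWZ}. We give a proof that is valid over any field.

\begin{lem}\label{lemg} If $d=4$ and $A$ is a domain generated in degree 1, then $g=4$.
\end{lem}
\proof Let $n=\dim A_1$. By the symmetry of the resolution, $p(t)=1-nt+r(t)-nt^{l-1}+t^l$, where $l\ge4$ and $r(t)$ has nonnegative coefficients, in degrees $2,\dots,l-2$. Descartes' rule of signs gives $g\le4$. The functional equation shows that $g$ is even, and $g\neq0$ as $A$ is infinite dimensional.

Suppose $g=2$, and take $0\ne x\in A_1$. If $\dim A_{i+1}=\dim A_i$, then $A_{i+1}=xA_i$, so $A_{j+1}=xA_j$ for all $j\ge i$ and $g=1$. Hence all coefficients of $(1-t)H_A(t)$ are at least 1. They are given by a quasi-polynomial for all $i\ge0$, and their Abel mean is $1/q(1)\le1$. So they all equal 1 and $p(t)=(1-t)^2$, contradicting $l\ge4$. \qed

\subsection{Local cohomology}

For a module $M$, put
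$$H^i_\m(M)=\varinjlim\underline{\Ext}^i_A(A/A_{\ge n},M),\qquad \Gamma M=\varinjlim\underline{\Hom}_A(A_{\ge n},M).$$
There is an exact sequence
\begin{equation}\label{eqgamma}
0\longrightarrow H^0_\m(M)\longrightarrow M\longrightarrow\Gamma M\longrightarrow H^1_\m(M)\longrightarrow0,
\end{equation}
and $H^0_\m(\Gamma M)=0$ because the right ideals $A_{\ge n}$ are finitely generated. The following facts belong to local duality (cf. \cite{VdB,MM}). We indicate the proofs, since they are needed without any chain condition.

\begin{lem}\label{lemloc} Let $M$ be any module.

{\rm(i)} As graded vector spaces, $H^i_\m(M)\cong\Tor^A_{d-i}(M,DA)(l)$ and $E^{d-i}M\cong (DH^i_\m(M))(l)$.

{\rm(ii)} If $M$ is bounded below and $H^0_\m(M)=0$, then $\pd M\le d-1$.

{\rm(iii)} If $E^iM=0$ for $i\le d-2$ and $E^{d-1}M$ is locally finite, then $\Gamma M=(\Gamma M)_{\le n}A$ for every $n\in\mathbb Z$.
\end{lem}
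\proof (i) A finite dimensional module $W$ has a finite resolution by finitely generated free modules, and $E^iW=0$ for $i\ne d$. Hence $\underline{\Ext}^i_A(W,M)\cong\Tor^A_{d-i}(M,E^dW)$, and $E^d$ is an exact duality on finite dimensional modules. The left module $\varinjlim E^d(A/A_{\ge n})$ is thus an essential extension of $\k(l)$ with the Hilbert series of the injective hull $DA(l)$, so it is $DA(l)$. This gives the first isomorphism, and the second is its dual.

(ii) Taking $W=\k$ shows that $\Tor_d^A(M,\k)$ is a shift of the socle of $M$.

(iii) By (i), $H^i_\m(M)=0$ for $i\ge2$ and $H^1_\m(M)$ is locally finite. Also by (i), the functors $H^i_\m$ with $i>0$ vanish on direct limits of finite dimensional modules. So (\ref{eqgamma}) gives $H^i_\m(\Gamma M)=0$ for $i\ge2$ and an exact sequence $0\to H^1_\m(M)\to H^1_\m(M)\to H^1_\m(\Gamma M)\to0$. Therefore all $H^i_\m(\Gamma M)$ vanish, that is, $\Tor^A_*(\Gamma M,DA)=0$. The left module $\k$ has a finite injective resolution by finite sums of shifts of $DA$. It follows that $\Gamma M\ot_A\k=0$, or $\Gamma M=(\Gamma M)\m$. The assertion follows by induction on the degree. \qed

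\section{Finite generation of syzygies}\label{sec2}

In this section $A$ is an Artin-Schelter regular domain of dimension $d\ge3$, and $g\ge3$.

\subsection{Morphisms of maximal rank}

\begin{lem}\label{lemmax} Assume that $\k$ is infinite. Let $F$ be a finitely generated free module and $I$ a finite direct sum of shifts of $DA$. There is $\psi\in\Hom_A(F,I)$ such that each $\psi_a:F_a\to I_a$ is injective or surjective.
\end{lem}
\proof The space $\Hom_A(F,I)$ is finite dimensional, and $F_a$ and $I_a$ are both nonzero for only finitely many $a$. For each $a$ the required condition is Zariski open, so it suffices to satisfy it for one $a$ at a time.

Choose $\psi$ with $\psi_a$ of the largest possible rank $r$. Suppose there are $0\ne x\in\ker\psi_a$ and $y\in I_a\setminus\psi(F_a)$. Since $A$ is a domain, $xA$ is free on $x$. Since $I$ is injective, there is $\varphi\in\Hom_A(F,I)$ with $\varphi(x)=y$. Take $x_1,\dots,x_r\in F_a$ with linearly independent images under $\psi$. The vectors $(\psi+c\varphi)(x_1),\dots,(\psi+c\varphi)(x_r),y$ are independent for $c=0$, hence for some nonzero $c\in\k$. As $(\psi+c\varphi)(x)=cy$, the map $(\psi+c\varphi)_a$ has rank greater than $r$, a contradiction. \qed

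For a finitely generated free module $F$, put
$$f(a)=\dim F_a,\qquad w_a=f(a+1)-f(a),\qquad v_a=w_{a+1}-w_a.$$
We call $F$ {\it admissible} if, for $a\ge0$, the function $f(a)$ is a polynomial of degree $g-1$ and the integers $f(a),w_a,v_a$ are positive. Since $g\ge3$, we then have $w_a\to\infty$.

\begin{lem}\label{lemadm} For every $j_0$ there is an admissible module $F=\bigoplus_\nu A(j_\nu)$ with all $j_\nu\ge j_0$.
\end{lem}
\proof For suitable $r$ and $s$, the polynomial $\phi(t)=(1+t+\cdots+t^{r-1})^s$ is divisible by $q(t)$. Let $G$ be the free module with Hilbert series $\phi(t)/p(t)$. Its only pole is at $t=1$, so its Hilbert function is eventually a polynomial of degree $g-1\ge2$ with positive leading coefficient. Take $F=G(j)$ with $j$ large. \qed

\subsection{An inequality for Betti numbers}

Let $Z$ be a locally finite module, concentrated in degrees $\ge0$, with $\pd Z\le2$. It need not be finitely generated. Write its minimal free resolution as
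$$0\longrightarrow P_2\longrightarrow P_1\longrightarrow P_0\longrightarrow Z\longrightarrow0,\qquad P_i=\bigoplus_{a\ge0}A(-a)^{\beta_{i,a}}.$$
All $\beta_{i,a}$ are finite. Put $\beta_a=\beta_{0,a}-\beta_{1,a}+\beta_{2,a}$, so that $\sum_a\beta_at^a=p(t)H_Z(t)$.

\begin{prop}\label{propineq} Let $F$ be admissible, and suppose that $\kappa=\dim\Ext^2_A(Z,F)$ is finite. Then for all $n\ge0$,
\begin{equation}\label{eqineq}
\sum_{a=0}^n\beta_a\bigl(f(n+1)-f(a)\bigr)\ \ge\ \beta_{0,n}w_n-\kappa.
\end{equation}
\end{prop}
\proof After extending scalars to a rational function field, $A$ is still a domain. The numbers in (\ref{eqineq}) do not change; for $\kappa$ this follows from Lemma \ref{lemloc}(i). So we may assume that $\k$ is infinite.

Fix $n$, and take $N>n$ so large that $f(b)\le f(N)$ for all $b\le N$. Let $F'$ be the free left module with the same Hilbert series as $F$, and let $I=(DF')(-N)$. Then $\dim I_a=f(N-a)$. Choose
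$$\psi:F^{\op f(N)}\longrightarrow I^{\op f(n+1)}$$
as in Lemma \ref{lemmax}, and let $X$ be its image and $Y$ its cokernel. Then
$$\dim Y_a=\max\{0,\ f(n+1)f(N-a)-f(N)f(a)\}.$$
In particular $Y_a=0$ for $a>n$. So the complex $\Hom_A(P_\bullet,Y)$ is finite dimensional, and its Euler characteristic gives
$$\sum_{a=0}^n\beta_a\dim Y_a\ \ge\ \dim\Hom_A(Z,Y)-\dim\Ext^1_A(Z,Y).$$

We estimate the two terms on the right. Since $Y_n\m=0$, every linear map $(Z/Z\m)_n\to Y_n$ defines a morphism $Z\to Y$. Hence $\dim\Hom_A(Z,Y)\ge\beta_{0,n}\dim Y_n$. Since $I$ is injective, $\Ext^1_A(Z,Y)\cong\Ext^2_A(Z,X)$. As $\pd Z\le2$, the latter space is a quotient of $\Ext^2_A(Z,F^{\op f(N)})$. Therefore
$$\sum_{a=0}^n\beta_a\dim Y_a\ \ge\ \beta_{0,n}\dim Y_n-\kappa f(N).$$
Divide by $f(N)$ and let $N\to\infty$. For $0\le a\le n$, the quotient $\dim Y_a/f(N)$ tends to $f(n+1)-f(a)$, and (\ref{eqineq}) follows. \qed

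\begin{prop}\label{propfg} Let $Z$ be a locally finite module, bounded below, with $\pd Z\le2$.

{\rm(i)} If $E^2Z$ is locally finite and $(1-t)^{g-1}H_Z(t)$ is bounded as $t\to1^-$, then $Z$ is finitely generated.

{\rm(ii)} If $E^2Z$ is finite dimensional and $(1-t)^{g-1}H_Z(t)\to0$ as $t\to1^-$, then $Z=0$.
\end{prop}
\proof (i) Shift $Z$ into degrees $\ge0$ and choose an admissible $F$. Then $\kappa$ is finite. Define integers $\delta_n$ by
$$\sum_{n\ge0}\delta_nt^n=(1-t)^{-2}\sum_{a\ge0}\beta_at^a=(1-t)^{g-2}q(t)H_Z(t).$$
Summing by parts twice, we find that the left side of (\ref{eqineq}) equals $\delta_nw_n-\sum_{a<n}\delta_av_a$. Put
$$s_n=\frac1{w_n}\Bigl(\sum_{a=0}^{n-1}\delta_av_a-\kappa\Bigr).$$
Then (\ref{eqineq}) and the definition of $s_n$ give
\begin{equation}\label{eqrec}
\delta_n\ge s_n+\beta_{0,n},\qquad w_{n+1}s_{n+1}=w_ns_n+v_n\delta_n.
\end{equation}
Since $w_{n+1}=w_n+v_n$, the number $s_{n+1}$ is a weighted mean of $s_n$ and $\delta_n\ge s_n$. So the sequence $(s_n)$ is nondecreasing. For each $m$ we have $\delta_n\ge s_m$ for all $n\ge m$, whence
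\begin{equation}\label{eqabel}
s_m\le\liminf_{t\to1^-}\,(1-t)\sum_n\delta_nt^n=q(1)\liminf_{t\to1^-}\,(1-t)^{g-1}H_Z(t).
\end{equation}
Thus $(s_n)$ is bounded. Let $\sigma$ be the least integer with $s_n\le\sigma$ for all $n$. For large $n$ we have $s_n>\sigma-1$, and so $\delta_n\ge\sigma$ because $\delta_n$ is an integer. By (\ref{eqrec}),
$$w_{n+1}(\sigma-s_{n+1})=w_n(\sigma-s_n)-v_n(\delta_n-\sigma).$$
The numbers $w_n(\sigma-s_n)$ are nonnegative integers, and they are eventually nonincreasing. Hence they are eventually constant. It follows that $\delta_n=\sigma$ for large $n$, and that $\sigma-s_n\to0$ since $w_n\to\infty$. Now (\ref{eqrec}) gives $\beta_{0,n}\le\sigma-s_n<1$ for large $n$. So $Z$ is finitely generated.

(ii) By Lemma \ref{lemadm} we may choose $F$ with $\kappa=0$, so that $s_0=0$. Then (\ref{eqabel}) forces $s_n=0$ for all $n$. By (\ref{eqrec}), all $\delta_n$ and all $\beta_{0,n}$ vanish. \qed

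\subsection{Coherence}

\begin{thm}\label{thmsub} Let $K$ be a submodule of a finitely generated free module $P$. If $\pd K\le2$ and $E^2K$ is locally finite, then $K$ is finitely generated.
\end{thm}
\proof Choose a homogeneous basis of $K\ot_AQ$ inside $K$, and extend it to a basis of $P\ot_AQ$ by homogeneous elements of $P$. The two parts of this basis generate free submodules $P'\subseteq K$ and $P''\subseteq P$. We have $K\cap P''=0$, and the ranks of $P'$ and $P''$ add up to that of $P$.

Let $Z=K/P'$. Then $\pd Z\le2$ and $E^2Z\cong E^2K$. Coefficientwise,
$$H_Z(t)\le H_P(t)-H_{P'}(t)-H_{P''}(t).$$
The right side is $H_A(t)$ times a Laurent polynomial vanishing at $t=1$. So $Z$ is finitely generated by Proposition \ref{propfg}(i), and hence so is $K$. \qed

\begin{thm}\label{thmA} Let $M$ be a finitely generated module with minimal free resolution $P_\bullet$. If $P_0,\dots,P_{d-3}$ are finitely generated, then all $P_i$ are finitely generated. If $d=4$, then $A$ is graded coherent on both sides.
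\end{thm}
\proof Let $K\subseteq P_{d-3}$ be the image of $P_{d-2}$. Then $\pd K\le2$ and $E^2K\cong E^dM$. By Lemma \ref{lemloc}(i), $E^dM$ is a shift of the dual of the submodule $H^0_\m(M)$ of $M$, so it is locally finite. By Theorem \ref{thmsub}, $K$ is finitely generated, and so is $P_{d-2}$. Repeat the argument with the successive syzygies of $M$ in place of $M$.

For $d=4$ the hypothesis says that $M$ is finitely presented. Taking $M=A/\fa$ shows that every finitely generated right ideal $\fa$ is finitely presented. \qed

\section{Regular domains of dimension 4}\label{sec3}

In this section $A$ is an Artin-Schelter regular domain with $d=g=4$. By Theorem \ref{thmA}, the finitely presented modules form an abelian category which is closed under finitely generated submodules. Each such module $M$ has a finite resolution by finitely generated free modules, and the left modules $E^iM$ are finitely presented.

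\subsection{Multiplicities and the double Ext spectral sequence}

Let $M$ be finitely presented. Then $H_M(t)=c_M(t)/p(t)$ with $c_M\in\mathbb Z[t,t^{-1}]$, and for $M\ne0$ the order of the pole of $H_M$ at $t=1$ is $\GK M$ \cite[Corollary 2.2]{StZ}. We set $\GK0=-\infty$. For $0\le s\le4$ and $\GK M\le s$, define
$$e_s(M)=\left.\frac{c_M(t)}{(1-t)^{4-s}}\right|_{t=1}.$$
This is a nonnegative integer, it is additive on exact sequences, and it vanishes if and only if $\GK M<s$. Dualizing a free resolution gives $\sum_i(-1)^ic_{E^iM}(t)=c_M(t^{-1})$. Hence, if $M$ and all $E^iM$ have Gelfand-Kirillov dimension at most $s$, then
\begin{equation}\label{eqrecip}
\sum_{i=0}^4(-1)^ie_s(E^iM)=(-1)^se_s(M).
\end{equation}

Note that $e_4(M)$ is the rank of $M\ot_AQ$, and that $Q\ot_AE^iM\cong\underline{\Ext}^i_Q(M\ot_AQ,Q)$. Therefore $\GK E^iM\le3$ for $i\ge1$, and $E^0M=0$ if and only if $\GK M\le3$. The module $E^4M$ is finitely generated, and it is bounded above by Lemma \ref{lemloc}(i), so it is finite dimensional. Consequently
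\begin{equation}\label{eqvan}
E^0E^jM=0\ \text{ for }j\ge1,\qquad E^iE^4M=0\ \text{ for }i\le3.
\end{equation}

As in \cite{ATV2}, biduality for the resolution of $M$ gives a spectral sequence whose second page has $E^iE^jM$ in position $(i,j)$. Its differentials go from $(i,j)$ to $(i+r,j+r-1)$, $r\ge2$. It converges to $M$, so only the terms with $i=j$ can survive. Let $j(M)$ denote the {\it grade} of $M$, the least $i$ with $E^iM\ne0$.

\begin{lem}\label{lemgrade} If $M$ is finitely presented, then $j(E^3M)\ge3$.
\end{lem}
\proof Let $N=E^3M$. By (\ref{eqvan}), $E^0N=0$ and no nonzero differential enters or leaves position $(1,3)$. So $E^1N=0$. The only possible nonzero differential at $(2,3)$ goes to $(4,4)$. So $E^2N$ embeds in $E^4E^4M$ and is finite dimensional.

In the spectral sequence for $N$, no nonzero differential enters or leaves $(4,2)$, since $E^0N=E^1N=0$. Hence $E^4E^2N=0$. As $E^2N$ is finite dimensional, it is zero. \qed

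\subsection{Pure modules}

We will show that a module of grade at least 3 has Gelfand-Kirillov dimension at most 1. For this we have to work with quotients which are not known to be finitely presented.

After rescaling the grading, we may assume that the degrees occurring in $A$ have greatest common divisor 1. Since $A$ is a domain, $A_i\ne0$ for all large $i$, and for such $i$ we have $\dim A_{n+i}\ge\dim A_n$ for all $n$. Since $g=4$, it follows that there is $\gamma>0$ with
\begin{equation}\label{eqcubic}
\dim A_i\ge\gamma i^3\quad\text{for all large } i.
\end{equation}

For a nonzero right ideal $\fa$, define
$$\varepsilon(\fa)=\min\{e_3(A/\fa'):\ 0\ne\fa'\subseteq\fa,\ \fa'\text{ finitely generated}\}.$$
We have $e_3(A/xA)=i$ for $0\ne x\in A_i$. Thus
\begin{equation}\label{eqlow}
\fa_i=0\quad\text{for } i<\varepsilon(\fa).
\end{equation}
We call a module $B$ {\it pure} if every nonzero homogeneous $u\in B$ satisfies $\ann(u)\ne0$ and $\varepsilon(\ann(u))>0$. Submodules of pure modules are pure. A pure module has no nonzero finite dimensional submodule. By the Ore condition, finitely many of its homogeneous elements have a nonzero common annihilator.

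For a finitely generated right ideal $\fa'$ and a homogeneous $x\in A$, write $(\fa':x)=\{y\in A:xy\in\fa'\}$. The module $A/(\fa':x)$ is a shift of $(\fa'+xA)/\fa'$. In particular, $(\fa':x)$ is finitely generated, by coherence.

\begin{lem}\label{lemchain} Let $\fa\ne0$ be the annihilator of a set of homogeneous elements of a pure module. If $\fa\subsetneq\fb$, then $\varepsilon(\fb)<\varepsilon(\fa)$.
\end{lem}
\proof Choose a nonzero finitely generated $\fa'\subseteq\fa$ with $e_3(A/\fa')=\varepsilon(\fa)$, and a homogeneous $x\in\fb\setminus\fa$. Some element $u$ of the given set has $ux\ne0$, and $(\fa':x)\subseteq\ann(ux)$. By purity, $e_3((\fa'+xA)/\fa')>0$. Hence $\varepsilon(\fb)\le e_3(A/(\fa'+xA))<\varepsilon(\fa)$. \qed

The next lemma says that a pure module which is small in $l$ consecutive degrees is small in all much lower degrees.

\begin{lem}\label{lemneck} For every integer $c\ge1$ there is an integer $m\ge1$ with the following property. If $B$ is pure and $\sum_{i=n}^{n+l-1}\dim B_i\le c$ for some $n$, then $\dim B_a\le2mc$ for all $a\le n-m$.
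\end{lem}
\proof By (\ref{eqcubic}), we may choose $m$ so that $\dim A_i>2mc(i+1)$ for $m\le i\le2m$. We claim that
$$a\le n,\quad \dim B_a>2mc,\quad m\le i\le 2m\qquad\Longrightarrow\qquad\dim B_{a+i}>2mc.$$

To see this, choose successively, for $\nu=0,\dots,i$, a nonzero $u_\nu\in B_a$ and a homogeneous $x_\nu\in A$ such that
$$u_\nu x_0=\cdots=u_\nu x_{\nu-1}=0,\qquad u_\nu x_\nu\ne0,\qquad n\le a+\deg x_\nu<n+l.$$
The element $u_\nu$ exists because it is subject to at most $\nu c\le2mc$ linear conditions. The element $x_\nu$ exists because $u_\nu A$ is infinite dimensional and $A$ is generated in degrees at most $l$.

Let $\fa^{(\nu)}$ be the annihilator of $\{u_\nu,\dots,u_i\}$, with $\fa^{(i+1)}=A$. Then $x_\nu\in\fa^{(\nu+1)}\setminus\fa^{(\nu)}$, so $\varepsilon(\fa^{(0)})\ge i+1$ by Lemma \ref{lemchain}. By (\ref{eqlow}), the map $A_i\to B_{a+i}^{\op(i+1)}$, $y\mapsto(u_0y,\dots,u_iy)$, is injective. The claim follows from the choice of $m$.

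If $a\le n-m$, then $n-a$ is a sum of integers between $m$ and $2m$. So $\dim B_a>2mc$ would imply $\dim B_n>2mc$, contrary to the hypothesis. \qed

\begin{lem}\label{lempure} Let $N$ be finitely presented with $\GK N\le3$. Let $T$ be the sum of all finitely generated submodules of $N$ of Gelfand-Kirillov dimension at most 2, and let $C=N/T$. Then $C\subseteq\Gamma C$, and $\Gamma C$ is pure.
\end{lem}
\proof Since $N\ot_AQ=0$, all homogeneous elements of $C$ have nonzero annihilators. Suppose that $u\in N$ is homogeneous and $u\fa'\subseteq T$, where $\fa'$ is finitely generated and $\GK A/\fa'\le2$. Then $u\fa'$ and $uA/u\fa'$ both have Gelfand-Kirillov dimension at most 2, so $u\in T$. Hence $C$ is pure. In particular $H^0_\m(C)=0$ and $C\subseteq\Gamma C$.

Let $u\in\Gamma C$ be homogeneous and nonzero. Since $H^0_\m(\Gamma C)=0$, the sequence (\ref{eqgamma}) provides a homogeneous $x$ with $0\ne ux\in C$. Then $\ann(u)\supseteq x\ann(ux)\ne0$. If $\ann(u)$ contained a finitely generated $\fa'$ with $\GK A/\fa'\le2$, then $(\fa':x)$ would be a right ideal of the same kind inside $\ann(ux)$. This is impossible because $C$ is pure. \qed

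\subsection{Modules of grade at least 3}

\begin{prop}\label{propgrade} If $N$ is finitely presented and $j(N)\ge3$, then $\GK N\le1$.
\end{prop}
\proof Since $E^0N=0$, we have $\GK N\le3$. Let $T$ and $C=N/T$ be as in Lemma \ref{lempure}, and let $B$ be the image of $\Gamma N\to\Gamma C$. Then $B$ is pure and contains $C$. By (\ref{eqgamma}) and Lemma \ref{lemloc}, $B$ is locally finite and
\begin{equation}\label{eqgen}
B=B_{\le n}A\quad\text{for every }n\in\mathbb Z.
\end{equation}

We first show that the Hilbert function of $C$ is bounded. By Lemma \ref{lemneck} there are $b$ and $n_0$ with $\dim B_a\le b$ for all $a\le n_0$. Choose $\mu$ with $\dim A_\mu>(\mu+1)b$. For $n\le n_0-\mu$, let $\fp^{(n)}$ be the right ideal annihilating $B_{\le n}$. Pick homogeneous elements of $B_{\le n}$ one after another, each strictly decreasing the common annihilator. If we could pick $\mu+1$ of them, then by Lemma \ref{lemchain} and (\ref{eqlow}) their annihilator would be zero in degree $\mu$. This would give $\dim A_\mu\le(\mu+1)b$. Hence $\fp^{(n)}$ is the annihilator of at most $\mu$ homogeneous elements of $B_{\le n}$. It follows that $\fp^{(n)}\ne0$ and
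$$\dim(A/\fp^{(n)})_i\le\mu b\quad\text{for } i\le n_0-n.$$
The right ideals $\fp^{(n)}$ increase as $n$ decreases. By Lemma \ref{lemchain} they are equal to a fixed $\fp$ for all $n\ll0$. Then $\dim(A/\fp)_i\le\mu b$ for all $i$. By (\ref{eqgen}), the finitely generated module $C$ lies in a submodule of $B$ generated by finitely many homogeneous elements killed by $\fp$. So there is $c_0\ge1$ with $\dim C_i\le c_0$ for all $i$.

Next we show that $\Gamma C$ is locally finite. Let $m$ be the integer attached to $c=lc_0$ by Lemma \ref{lemneck}, and let $W$ be a finite dimensional subspace of $(\Gamma C)_a$. The module $C+WA$ is pure, and it agrees with $C$ in all large degrees. Applying Lemma \ref{lemneck} to it with $n$ large, we get $\dim W\le2mc$. Hence $\dim(\Gamma C)_a\le2mc$.

Now write $C=P/K$ with $P$ finitely generated and free. By Lemma \ref{lemloc}(ii), $\pd K\le2$. By Lemma \ref{lemloc}(i), $E^2K\cong E^3C$ is a shift of the dual of $\Gamma C/C$, so it is locally finite. Theorem \ref{thmsub} shows that $K$ is finitely generated. Thus $C$ is finitely presented and $T$ is finitely generated. It follows that $\GK T\le2$, and hence $\GK N\le2$.

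By Lemma \ref{lemgrade}, the same conclusion applies to $E^3N$. So (\ref{eqrecip}) holds with $s=2$, and reads $-e_2(E^3N)=e_2(N)$. Both multiplicities are nonnegative, so $e_2(N)=0$. \qed

\subsection{The noetherian property}

\begin{prop}\label{propcm} Let $M$ be finitely presented.

{\rm(i)} $\GK E^iM\le4-i$ for all $i$.

{\rm(ii)} If $\GK M\le s$, where $0\le s\le 4$, then $j(M)\ge4-s$ and $e_s(E^{4-s}M)=e_s(M)$.
\end{prop}
\proof (i) The cases $i=0,1,4$ were noted above. The case $i=3$ follows from Lemma \ref{lemgrade} and Proposition \ref{propgrade}. Let $N=E^2M$. In the spectral sequence for $M$, no differential enters $(1,2)$, and those leaving it end at $(3,3)$ and $(4,4)$. Hence $\GK E^1N\le1$. Applying (\ref{eqrecip}) to $N$ with $s=3$, we obtain $e_3(E^2N)=-e_3(N)$. So $e_3(N)=0$.

(ii) Once $j(M)\ge4-s$ is known, the formula for $e_s$ follows from (i) and (\ref{eqrecip}). The bound on the grade is clear for $s=4,3,0$.

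Let $s=2$ and $Z=E^1M$. By the case $s=3$, we have $e_3(Z)=e_3(M)=0$. Write $M=P/K$ with $P$ finitely generated and free, so that $Z\cong E^0K/E^0P$. As $K$ is finitely presented, $E^0K$ is the kernel of a morphism between finitely generated free left modules. If $M'$ is the cokernel of that morphism, then $\pd E^0K\le2$ and $E^2E^0K\cong E^4M'$. Thus $\pd Z\le2$ and $E^2Z$ is finite dimensional. Proposition \ref{propfg}(ii) gives $Z=0$.

Let $s=1$ and $N=E^2M$. By the case $s=2$, we have $E^0M=E^1M=0$ and $\GK N\le1$. The same case, applied to $N$, gives $E^0N=E^1N=0$ and $\GK E^2N\le1$. In the spectral sequence for $M$, no nonzero differential enters or leaves $(3,2)$ or $(4,2)$, so $E^3N=E^4N=0$. Now (\ref{eqrecip}) gives $e_1(E^2N)=-e_1(N)$. Hence $N$ is finite dimensional, and $N=0$ because $E^4N=0$. \qed

Recall that a noetherian algebra of finite global dimension is {\it Auslander regular} if, on both sides, every submodule of $E^iM$ has grade at least $i$ for all finitely generated $M$ and all $i$. It is {\it Cohen-Macaulay} if $j(M)+\GK M=\GK A$ for all nonzero finitely generated $M$. For connected graded algebras it suffices to check these conditions on graded modules (cf. \cite{Le,SZ}).

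\begin{thm}\label{thmB} Let $A$ be an Artin-Schelter regular domain of dimension 4 which is generated in degree 1 or satisfies $\GK A=4$. Then $A$ is left and right noetherian, Auslander regular and Cohen-Macaulay.
\end{thm}
\proof By Lemma \ref{lemg}, $g=4$ in both cases. We prove by induction on $s\le4$ that, in a finitely presented module $M$, every chain $N_1\subseteq N_2\subseteq\cdots$ of finitely generated submodules with $\GK N_i\le s$ is stationary. For $s<0$ all $N_i$ are zero. For $s\ge0$, consider the exact sequence
$$E^{4-s}M\longrightarrow E^{4-s}N_i\longrightarrow E^{5-s}(M/N_i).$$
By Proposition \ref{propcm}, the last term has Gelfand-Kirillov dimension less than $s$, and
$$e_s(N_i)=e_s(E^{4-s}N_i)\le e_s(E^{4-s}M).$$
So the nondecreasing sequence of integers $e_s(N_i)$ is constant from some index $i_0$ on. The submodules $N_i/N_{i_0}$ of $M/N_{i_0}$, for $i\ge i_0$, have Gelfand-Kirillov dimension at most $s-1$, and the induction hypothesis applies.

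Taking $M=A$ and $s=4$, we see that every graded right ideal is finitely generated. Since $A$ is positively graded, it is right noetherian. By symmetry it is left noetherian. Proposition \ref{propcm}(ii) gives $j(M)=4-\GK M$ for $M\neq0$. Together with Proposition \ref{propcm}(i), this also gives the Auslander condition. \qed

Combining this with the result \cite[Theorem 3.9]{ATV2} quoted in the introduction, we obtain the following.

\begin{cor} For an Artin-Schelter regular algebra $A$ of global and Gelfand-Kirillov dimension 4, the following are equivalent:

{\rm(i)} $A$ is a domain;

{\rm(ii)} $A$ is noetherian;

{\rm(iii)} $A$ is noetherian, Auslander regular and Cohen-Macaulay.
\end{cor}

\section{PBW deformations of regular domains of dimension 4}\label{sec4}

\subsection{Generalized smash products}

Let $A$ be as in Theorem \ref{thmB}, and let $S$ be a finite dimensional algebra placed in degree 0. Following \cite[Section 3]{HVZ}, let $\Psi:S\ot A\to A\ot S$ be a bijective braiding which preserves degrees and makes $(S,A,\Psi)$ an entwining structure. This means that $A\ot S$ is a graded algebra $A\#S$, with subalgebras $A$ and $S$, in which $as=a\ot s$ and $sa=\Psi(s\ot a)$. A {\it PBW deformation} of a positively graded algebra $B$ is an algebra $U$ with an exhaustive filtration $0=F_{-1}U\subseteq F_0U\subseteq\cdots$ such that $gr(U)\cong B$.

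\begin{thm} Let $A$, $S$ and $\Psi$ be as above.

{\rm(i)} Every PBW deformation of $A\#S$ is left and right noetherian.

{\rm(ii)} Every PBW deformation of $A$ is a noetherian domain which is Auslander regular and Cohen-Macaulay.
\end{thm}
\proof Since $\Psi$ is bijective, $A\#S$ is finitely generated as a left and as a right $A$-module. So it is noetherian by Theorem \ref{thmB}. A positively filtered algebra is noetherian, or a domain, whenever its associated graded algebra is. When the latter is connected graded, noetherian, Auslander regular and Cohen-Macaulay, the last two properties lift as well (\cite{Bj}, \cite[Lemma 4.4]{SZ}). \qed

In particular, (i) applies to the skew group algebra $A\#\k G$ of any finite group of graded automorphisms of $A$, including the case where the characteristic of $\k$ divides the order of $G$.

\vspace{5mm}

\end{document}
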